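\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Scattering for the critical Beam equation]{Scattering for the energy-critical Beam equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for the defocusing energy-critical Beam equation $u_{tt}+\Delta^2u+mu+|u|^{8/(n-4)}u=0$ for all $n\ge5$, all $m\ge0$ and all data of finite energy, without symmetry. The same holds for the focusing equation below the ground state. The equation has no Galilean invariance, no conserved mass and no finite speed of propagation, so that neither the position nor the scale of a critical solution is controlled by the usual means. We use a Virial estimate in the directions transverse to the trajectory of the solution to reduce to a self-similar regime, which we then exclude by unique continuation.
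\end{abstract}

\maketitle

This paper is concerned with large solutions of the energy-critical Beam equation
\begin{equation}\label{Beam}
\partial_t^2u+\Delta^2u+mu+\lambda|u|^{p-1}u=0,\qquad p=\frac{n+4}{n-4},
\end{equation}
where $u$ is real valued, $x\in\R^n$, $n\ge5$, $m\ge0$, and $\lambda=1$ (defocusing) or $\lambda=-1$ (focusing). Levandosky \cite{Lev} studied small solutions of the Beam equation, and Levandosky and Strauss \cite{LevStr} found a Morawetz estimate and conjectured scattering in the defocusing case. For $m>0$ and energy-subcritical powers larger than $1+8/n$, Pausader proved the conjecture in \cite{Pau1} when $n\ge5$ and in \cite{Pau2} when $2\le n\le4$. At the critical power, conservation of energy no longer suffices to continue a solution. To our knowledge, even global existence for large data was open in the defocusing case.

The methods developed for neighboring critical equations rely on structure that \eqref{Beam} lacks. For the wave equation, Kenig and Merle \cite{KM2} use finite speed of propagation and Lorentz transformations. For the fourth-order Schr\"odinger equation, Pausader \cite{Pau3} and Miao, Xu and Zhao \cite{MXZ} use the conservation of mass and interaction Morawetz estimates.

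Let $\En_m$ be $H^2\times L^2$ if $m>0$ and $\dot H^2\times L^2$ if $m=0$. For $\phi=(\phi_0,\phi_1)$ we set
\begin{equation*}
\|\phi\|_{\En_m}^2=\int_{\R^n}\left((\Delta\phi_0)^2+m\phi_0^2+\phi_1^2\right)dx,\qquad
E_m(\phi)=\frac12\|\phi\|_{\En_m}^2+\frac{\lambda}{p+1}\|\phi_0\|_{L^{p+1}}^{p+1}.
\end{equation*}
Let $W=c_n(1+|x|^2)^{-(n-4)/2}$ be the ground state, which solves $\Delta^2W=W^p$, and let $\kappa=\|\Delta W\|_{L^2}^2$. We prove the following theorem. Strong solutions are defined in Section \ref{SecNot}.

\begin{theorem}\label{MainThm}
Let $n\ge5$, $m\ge0$, $\lambda=\pm1$ and $\phi\in\En_m$. When $\lambda=-1$, assume that
\begin{equation}\label{Below}
E_m(\phi)<2\kappa/n\quad\text{and}\quad\|\Delta\phi_0\|_{L^2}^2<\kappa.
\end{equation}
Then the strong solution $u$ of \eqref{Beam} with data $\phi$ is global, and there are solutions $v^\pm$ of $v_{tt}+\Delta^2v+mv=0$ such that
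$$\|(u,u_t)(t)-(v^\pm,v^\pm_t)(t)\|_{\En_m}\to0\quad\text{as }t\to\pm\infty.$$
\end{theorem}

When $m=0$ the threshold in \eqref{Below} is sharp, since $W$ is a stationary solution of energy $2\kappa/n$. Theorem \ref{MainThm} follows from a bound on the norm
\begin{equation}\label{DefS}
\|u\|_{S(I)}=\|u\|_{L^q(I\times\R^n)},\qquad q=\frac{2(n+2)}{n-4},
\end{equation}
which depends on the energy but not on $m$, see Theorem \ref{Thm2}.

\medskip

We follow the concentration-compactness scheme of Kenig and Merle \cite{KM1,KM2}. Call $\phi\in\En_m$ \emph{admissible} if $\lambda=1$, or if $\lambda=-1$ and \eqref{Below} holds. Let $E_*=+\infty$ in the first case and $E_*=2\kappa/n$ in the second. We set
\begin{equation}\label{DefLambda}
\Lambda(E)=\sup\|u\|_{S(I)},\qquad E_{max}=\sup\{E<E_*:\Lambda(E)<+\infty\},
\end{equation}
where the first supremum runs over all $m\ge0$, all intervals $I$, and all solutions on $I$ with admissible data of energy at most $E$. If $E_{max}<E_*$, there is a nonzero solution which is compact up to a translation $y(t)$ and a scale $\rho(t)$.

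The idea we use against this solution comes from Pausader \cite{Pau2}: a Virial identity in a direction orthogonal to the momentum does not see the motion of the solution. Inui, Komada and Nishimura \cite{IKN} and Inui and Nishimura \cite{IN} recently applied it to subcritical focusing Schr\"odinger models, and showed that the transverse Virial functional is positive below the ground state. See also Candy and Nakanishi \cite{CN} for another rigidity theorem without Galilean invariance. In all these works the scale is constant. Here the momentum need not be defined, and the speed, which may be as large as $1/\rho(t)$, need not be bounded. We therefore let the transverse directions depend on the point. We replace the field $x-(x\cdot e)e$, where $e$ is the direction of the momentum, by $x-f(x)$, where $f$ is a Lipschitz map close to the identity which collapses all directions but one along the trajectory. This yields
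$$|t_2-t_1|\lesssim\rho(t_1)^2+\rho(t_2)^2,$$
and leaves only the self-similar regime $m=0$, $\rho(t)\simeq\sqrt t$. For Schr\"odinger equations that regime is excluded by a second conservation law, as in Killip, Tao and Visan \cite{KTV}. We show instead that such a solution has Gaussian decay, and then that it vanishes.

Section \ref{SecNot} contains the notation and the local theory. The critical solution is constructed in Section \ref{SecCrit}, and the Virial estimate is proved in Section \ref{SecVir}. In Section \ref{SecProof} we exclude the self-similar regime and conclude. The map $f$ is constructed in the appendix.

\section{Notations and local theory}\label{SecNot}

Implicit constants depend on $n$ and on the indicated subscripts. From Section \ref{SecCrit} on, they may also depend on $E_{max}$ and on the critical solution under study. We write $\bar u=(u,u_t)$, $\En=\En_0$, $F(u)=-\lambda|u|^{p-1}u$, $\omega=(\Delta^2+m)^{1/2}$, and
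$$L_m\phi=\cos(t\omega)\phi_0+\frac{\sin(t\omega)}{\omega}\phi_1,\qquad D_mh=\int_0^t\frac{\sin((t-s)\omega)}{\omega}h(s)\,ds.$$
We let $q_0=2(n+2)/n$, $q_1=2(n+4)/n$ and $N(I)=L^{q_0'}(I\times\R^n)$. Since $q_0'=q/p$, we have $\|F(u)\|_N=\|u\|_S^p$. For $\rho>0$ and $y\in\R^n$, let
$$g_{\rho,y}\phi=\left(\rho^{\frac{n-4}2}\phi_0(y+\rho\,\cdot),\ \rho^{\frac n2}\phi_1(y+\rho\,\cdot)\right).$$
If $u$ solves \eqref{Beam}, then $\rho^{(n-4)/2}u(s+\rho^2t,y+\rho x)$ solves \eqref{Beam} with mass $\rho^4m$ and data $g_{\rho,y}\bar u(s)$. It has the same energy and the same $S$-norm.

The letter $M$ denotes a dyadic number. We fix a smooth real radial function $\vartheta$, supported in $1/2\le|\xi|\le2$, with $\sum_M\vartheta(\xi/M)^2=1$ for $\xi\neq0$. We let $Q_M=\vartheta(D/M)$ and $P_M=Q_M^2$. Besides Mikhlin's theorem, we use that a bounded function of $\xi_1$ with bounded variation is a multiplier on $L^r$, $1<r<\infty$, with norm controlled by its supremum and its variation.

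The following is a version of the Strichartz estimates of \cite{Pau1} which keeps track of $m$.

\begin{lemma}\label{LemStr}
Let $u_{tt}+\Delta^2u+mu=h$ on an interval $I\ni0$. With all norms taken over $I\times\R^n$,
\begin{align}
\|\Delta u\|_{L^\infty L^2}+\|\Delta u\|_{L^{q_0}}+\|u\|_S&\lesssim\|\bar u(0)\|_{\En_m}+\|h\|_N,\label{Str1}\\
\|\bar u\|_{L^\infty\En_m}&\lesssim\|\bar u(0)\|_{\En_m}+(1+\sqrt m\,|I|)\|h\|_N,\label{Str2}\\
\|u\|_S&\lesssim\Big(\sup_MM^{-\frac{n-4}2}\|P_Mu\|_{L^\infty}\Big)^{\frac4n}\|\Delta u\|_{L^{q_0}}^{\frac{n-4}n},\label{Refined}
\end{align}
where $\sqrt m\,|I|=0$ if $m=0$. If $m>0$, we also have
\begin{equation}\label{Str3}
\|\bar u\|_{L^\infty\En_m}+\|u\|_{L^{q_1}}\lesssim_m\|\bar u(0)\|_{\En_m}+\|h\|_N+\|h\|_{L^{q_1'}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the supremum in \eqref{Refined} and let $G$ be the maximal function of $\Delta u$ in $x$. Then $|u|\lesssim\sum_M\min(AM^{(n-4)/2},M^{-2}G)\lesssim A^{4/n}G^{(n-4)/n}$, which gives \eqref{Refined}.

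Let $\theta_M=M^2(M^4+m)^{-1/2}\le1$. On $|\xi|\simeq M$, the Hessian of $\omega$ is comparable to $\theta_M\mathrm{Id}$, and its derivatives of order $k\ge1$ are $O_k(\theta_MM^{2-k})$. By stationary phase, $\|e^{it\omega}P_M\|_{L^1\to L^\infty}\lesssim(\theta_M|t|)^{-n/2}$. By Keel and Tao \cite{KT}, if $a,\tilde a>2$ and $2/a+n/b=2/\tilde a+n/\tilde b=n/2$, then
\begin{equation}\label{Dyadic}
\|(\omega P_Mu,P_Mu_t)\|_{L^aL^b}\lesssim\theta_M^{-\frac1a}\|P_M\bar u(0)\|_{\En_m}+\theta_M^{-\frac1a-\frac1{\tilde a}}\|P_Mh\|_{L^{\tilde a'}L^{\tilde b'}}.
\end{equation}
Replacing $\omega P_Mu$ by $\Delta P_Mu$ gains a factor $\theta_M$, which absorbs the losses. Summing with the Littlewood--Paley inequality, we bound the first two terms in \eqref{Str1}. The third is bounded by \eqref{Refined}, since $A\lesssim\|\Delta u\|_{L^\infty L^2}$.

In \eqref{Str2} and \eqref{Str3}, the frequencies $M\ge m^{1/4}$ are treated in the same way, because $\theta_M\simeq1$ for them. For the other frequencies, Bernstein's inequality gives $\|P_{\le m^{1/4}}h\|_{L^1L^2}\lesssim(\sqrt m\,|I|)^{1/q_0}\|h\|_N$, whence \eqref{Str2}. To get \eqref{Str3}, we use \eqref{Dyadic} with $\tilde a=q_1$ and $a\in\{q_1,\infty\}$. Each loss $\theta_M^{-1/q_1}\simeq_mM^{-2/q_1}$ is exactly compensated by Bernstein's inequality.
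\end{proof}

A \emph{strong solution} on $I$ is a solution of the Duhamel equation such that $\bar u\in C(I,\En_m)$ and $u\in S(J)$ for all compact $J\subset I$. Since
\begin{equation}\label{Diff}
|F(u)-F(v)|\lesssim(|v|^{p-1}+|u-v|^{p-1})|u-v|,
\end{equation}
a contraction argument in $S$ gives a unique maximal strong solution for each $\phi\in\En_m$. Its $S$-norm is infinite near any finite endpoint of its lifespan. If $\|\phi\|_{\En_m}$ is smaller than a constant independent of $m$, then $\|u\|_{S(\R)}\lesssim\|\phi\|_{\En_m}$. By \eqref{Dyadic} and Bernstein's inequality, $u_t$ lies in $L^{q_0}(J\times\R^n)$, the dual of $N(J)$. The usual computation, applied to frequency truncations, then shows that the energy is conserved.

The sharp Sobolev inequality, see Lieb \cite{Lieb}, reads
\begin{equation}\label{Sob}
\kappa^{-1}\|f\|_{L^{p+1}}^{p+1}\le\left(\kappa^{-1}\|\Delta f\|_{L^2}^2\right)^{\frac n{n-4}}.
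\end{equation}
Consequently, if $\lambda=1$ or if $\|\Delta\phi_0\|_{L^2}^2\le\kappa$, then
\begin{equation}\label{Coer}
E_m(\phi)\ge\frac2n\|\phi\|_{\En_m}^2.
\end{equation}
By continuity in time, admissibility is preserved by the flow, and we may speak of admissible solutions. We also see that $E_{max}>0$.

\begin{proposition}\label{PropScat}
A maximal admissible solution with finite $S$-norm is global and scatters.
\end{proposition}

\begin{proof}
The solution is global and $F(u)\in N(\R)$. If $m=0$, we conclude by \eqref{Str2}. Let $m>0$. We have $\|F(u)\|_{L^{q_1'}}\le\|u\|_S^{p-1}\|u\|_{L^r}$ with $1/r=1/q_1'-4/(n+2)$, and $q_1\le r\le q$. On $J=[T,T']$, estimates \eqref{Str3} and \eqref{Coer} give
$$\|u\|_{L^{q_1}(J\times\R^n)}\lesssim_{m,u}1+\|u\|_{S(J)}^{p-1}\|u\|_{L^{q_1}(J\times\R^n)}.$$
The left side is finite, and the last term can be absorbed when $T$ is large. Negative times are similar. Thus $F(u)\in L^{q_1'}(\R^{1+n})$, and we conclude by \eqref{Str3}.
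\end{proof}

\begin{lemma}\label{LemStab}
For every $B$ there are $\varepsilon_0,C>0$, independent of $m$, with the following property. Let $0\in I$, $\phi\in\En_m$, $\|v\|_{S(I)}\le B$, and
$$\|v-L_m\phi-D_mF(v)\|_{S(I)}=\varepsilon\le\varepsilon_0.$$
Then the solution $u$ with data $\phi$ exists on $I$, and $\|u-v\|_{S(I)}\le C\varepsilon$.
\end{lemma}

\begin{proof}
By \eqref{Str1}, $\|u-v\|_{S([0,t])}\le\varepsilon+C\|F(u)-F(v)\|_{N([0,t])}$. Divide $I$ into $O_B(1)$ intervals on which $v$ is small in $S$, and use \eqref{Diff} and a continuity argument on each of them in turn.
\end{proof}

We write $(m_k,\phi^k)\to(m,\phi)$ if $m_k\to m$, $\phi^k\to\phi$ in $\En$, and $\sqrt{m_k}\,\phi^k_0\to\sqrt m\,\phi_0$ in $L^2$. The last limit is understood to be $0$ when $m=0$.

\begin{lemma}\label{LemCont}
Let $m_k\to m$, and let $u_k$ be maximal solutions with masses $m_k$.

\emph{(i)} Suppose that $(m_k,\bar u_k(0))\to(m,\bar u(0))$, where $u$ is a solution on $I\ni0$ with $\|u\|_{S(I)}<\infty$. Then $u_k$ exists on $I$ for large $k$, $u_k\to u$ in $S(I)$, and $\bar u_k\to\bar u$ in $C(J,\En)$ for all compact $J\subset I$.

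\emph{(ii)} Suppose that the $u_k$ are global and bounded in $S(\R)$, that $\bar u_k$ is bounded in $L^\infty\En$, and that $\bar u_k(0)\rightharpoonup0$ in $\En$. Then a subsequence of $u_k$ tends to $0$ almost everywhere.
\end{lemma}

\begin{proof}
In case (i), we claim that $L_{m_k}\bar u_k(0)\to L_m\bar u(0)$ in $S(\R)$, and that $D_{m_k}h\to D_mh$ in $S(\R)$ for each $h\in N(\R)$. By \eqref{Str1}, it suffices to check this for fixed data and sources with smooth spatial Fourier transforms, compactly supported in $\xi\ne0$ and in time. In that case it follows from dominated convergence and the dispersive estimate. Lemma \ref{LemStab} with $v=u$ now gives $u_k\to u$ in $S(I)$. The same density argument with \eqref{Str2} gives the convergence in $C(J,\En)$.

In case (ii), by Rellich's theorem, a subsequence converges almost everywhere to some $w\in S(\R)$. Then $F(u_k)\rightharpoonup F(w)$ in $N(\R)$. Testing the Duhamel formula against functions as above, we get $w=D_mF(w)$. By uniqueness, $w=0$.
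\end{proof}

\section{The critical solution and its compactness}\label{SecCrit}

In view of Proposition \ref{PropScat}, Theorem \ref{MainThm} follows from the next statement.

\begin{theorem}\label{Thm2}
Let $n\ge5$ and $\lambda=\pm1$. Then $\Lambda(E)<+\infty$ for all $E<E_*$.
\end{theorem}

Until the end of Section \ref{SecProof}, we assume by contradiction that $E_{max}<E_*$. We say that a maximal admissible solution, with some mass $m\ge0$, is \emph{critical} if its energy is at most $E_{max}$ and its $S$-norm is infinite both forward and backward in time. The arguments of this section are of a standard type, see \cite{BG,KM1,TVZ}, and Ibrahim, Masmoudi and Nakanishi \cite{IMN} for the disappearance of the mass under concentration. Because \eqref{DefLambda} involves all masses at once, it is enough to extract one profile.

\begin{lemma}\label{LemPS}
Let $u_k$ be maximal admissible solutions with masses $m_k$ and lifespans $I_k\ni0$, such that
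$$\limsup_kE_{m_k}(\bar u_k)\le E_{max},\qquad\|u_k\|_{S(I_k)}\to+\infty,\qquad\inf_k|P_1u_k(0,0)|>0.$$
Then, up to a subsequence, $(m_k,\bar u_k(0))\to(m,\phi)$, where $\phi$ is admissible and $E_m(\phi)\le E_{max}$.
\end{lemma}

\begin{proof}
The norms $\|u_k(0)\|_{L^2}$ are bounded from below, so $m_k$ is bounded by \eqref{Coer}. We may assume that $m_k\to m$, that $\bar u_k(0)\rightharpoonup\phi\ne0$ in $\En_m$, and that $u_k(0)\to\phi_0$ almost everywhere. Let $\phi^k=P_{>m_k^{1/8}}\phi$ if $m=0<m_k$, and $\phi^k=\phi$ otherwise. Then $(m_k,\phi^k)\to(m,\phi)$. Let $r^k=\bar u_k(0)-\phi^k$. Weak convergence and the Brezis--Lieb lemma \cite{BL} give
\begin{align*}
E_{m_k}(\bar u_k)&=E_m(\phi)+E_{m_k}(r^k)+o(1),\\
\|\Delta u_k(0)\|_{L^2}^2&=\|\Delta\phi_0\|_{L^2}^2+\|\Delta r^k_0\|_{L^2}^2+o(1).
\end{align*}
When $\lambda=-1$, the last line is at most $nE_{max}/2+o(1)<\kappa$. So \eqref{Coer} applies to $\phi$ and to $r^k$, both are admissible for large $k$, and $0<E_m(\phi)\le E_{max}$. It remains to show that $E_{m_k}(r^k)\to0$.

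If not, then along a subsequence the energies of $\phi$ and $r^k$ stay below a number smaller than $E_{max}$. Let $v$, $v_k$, $w_k$ be the solutions with data $\phi$, $\phi^k$, $r^k$ and masses $m$, $m_k$, $m_k$. Then $v\in S(\R)$ and $w_k$ is bounded in $S(\R)$. By Lemma \ref{LemCont}, $v_k\to v$ in $S(\R)$, and we may assume that $w_k\to0$ almost everywhere. For every $\varepsilon>0$,
$$\big(|F(v+w_k)-F(v)-F(w_k)|-\varepsilon|w_k|^p\big)_+\le C_\varepsilon|v|^p,$$
and the left side tends to $0$ in $N(\R)$ by dominated convergence. It follows that $F(v_k+w_k)-F(v_k)-F(w_k)\to0$ in $N(\R)$. Lemma \ref{LemStab}, applied to $v_k+w_k$, shows that $u_k$ is bounded in $S(\R)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{PropComp}
There exists a critical solution. For every critical solution $u$, with mass $m$ and lifespan $I$, there are functions $\rho:I\to2^{\mathbb Z}$ and $y:I\to\R^n$ such that
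\begin{equation}\label{MassBound}
m\rho(s)^4\lesssim1
\end{equation}
and such that the rescaled solutions
$$u^{[s]}(t,x)=\rho(s)^{\frac{n-4}2}u\big(s+\rho(s)^2t,\,y(s)+\rho(s)x\big)$$
have the following property. For any sequence $s_k\in I$, there is a critical solution $v$, defined near $0$, such that along a subsequence $\bar u^{[s_k]}\to\bar v$ in $C(J,\En)$ for all compact intervals $J$ in the lifespan of $v$. The mass of $v$ is $\lim m\rho(s_k)^4$.
\end{proposition}

\begin{proof}
Suppose that $u$ is admissible, with energy at most $E_{max}+1$, and that $\|u\|_{S(J)}=1$. By \eqref{Str1} and \eqref{Refined}, there are $s'\in J$, $\rho\in2^{\mathbb Z}$ and $y\in\R^n$ such that
\begin{equation}\label{Conc}
\rho^{\frac{n-4}2}|P_{1/\rho}u(s',y)|\gtrsim1.
\end{equation}
Take admissible solutions $u_k$ with energies at most $E_{max}+o(1)$ and $S$-norms tending to infinity. Choose $J_k$ with $\|u_k\|_{S(J_k)}=1$ so that the $S$-norms on both sides of $J_k$ tend to infinity. After we rescale and translate according to \eqref{Conc}, Lemma \ref{LemPS} applies. By Lemma \ref{LemCont}(i), the limit generates a solution with infinite $S$-norm in both time directions, that is, a critical solution.

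Now let $u$ be critical. For $s\in I$, let $J$ be the interval with left endpoint $s$ and $\|u\|_{S(J)}=1$, and define $s'$, $\rho(s)$, $y(s)$ by \eqref{Conc}. Then \eqref{MassBound} follows from \eqref{Coer}. Given $s_k$, let $u_k$ be the time translate of $u^{[s_k]}$ for which $s_k'$ corresponds to time $0$. Then $s_k$ corresponds to a time $t_k\le0$, and $\|u_k\|_{S([t_k,0])}\le1$. As above, a subsequence of the data of $u_k$ converges to the data of a critical solution $w$. Choose $T<0$ with $\|w\|_{S([T,0])}=2$. By Lemma \ref{LemCont}(i), $t_k>T$ for large $k$. We may thus assume that $t_k\to t_*\in[T,0]$, and $v=w(t_*+\cdot)$ has the required property.
\end{proof}

In particular, the set $K=\{g_{\rho(s),y(s)}\bar u(s):s\in I\}$ is precompact in $\En$, and $0$ is not in its closure.

\begin{corollary}\label{CorLoc}
Let $u$ be critical. There is $\tau_0>0$ such that, if $s\in I$ and $|t-s|\le\tau_0\rho(s)^2$, then
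\begin{equation}\label{LocConst}
t\in I,\qquad\rho(t)\simeq\rho(s),\qquad|y(t)-y(s)|\lesssim\rho(s).
\end{equation}
The set $K'=\{u^{[s]}(t):s\in I,\ |t|\le\tau_0\}$ is precompact in $\dot H^2$.
\end{corollary}

\begin{proof}
Let $s_k\in I$ and $t_k=s_k+\sigma_k\rho(s_k)^2$ with $\sigma_k\to0$. Along a subsequence, $t_k\in I$ and $\bar u^{[s_k]}(\sigma_k)$ converges in $\En$. The image of $\bar u^{[s_k]}(\sigma_k)$ under the transformation $g$ with parameters $\rho(t_k)/\rho(s_k)$ and $(y(t_k)-y(s_k))/\rho(s_k)$ belongs to $K$. If these parameters left every compact subset of $(0,\infty)\times\R^n$, the images would tend weakly to $0$, which is impossible in $K$. This proves \eqref{LocConst}, and the last assertion follows.
\end{proof}

\section{The transverse Virial estimate}\label{SecVir}

For $f\in\dot H^2$, we define a symmetric matrix and a number by
$$\Theta_{jk}(f)=2\int_{\R^n}\nabla\partial_jf\cdot\nabla\partial_kf\,dx+\frac{2\lambda}n\delta_{jk}\|f\|_{L^{p+1}}^{p+1},\qquad\mathcal V(f)=\tr\Theta(f)-\|\Theta(f)\|,$$
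where $\|\cdot\|$ is the operator norm. For a matrix $L$, the Virial identity formally reads
$$-\frac d{dt}\int_{\R^n}u_t\Big(Lx\cdot\nabla u+\frac{\tr L}2u\Big)dx=\tr(\Theta(u)L).$$
The identity used in \cite{Pau2} is of this form, with $L$ the projection on a direction orthogonal to the momentum. We take $L=\mathrm{Id}-D$. If $\|D\|_1$ denotes the sum of the singular values of $D$, then
\begin{equation}\label{Trace}
\tr\big(\Theta(f)(\mathrm{Id}-D)\big)\ge\mathcal V(f)-\varepsilon\|\Theta(f)\|\quad\text{whenever }\|D\|_1\le1+\varepsilon.
\end{equation}
The next lemma is a critical counterpart of the positivity results in \cite{IKN,IN}.

\begin{lemma}\label{LemPos}
If $(f,f_1)$ is admissible and $f\ne0$, then $\mathcal V(f)>0$. If $u$ is critical, there is $\alpha>0$ such that
\begin{equation}\label{LowerV}
\int_s^{s+\tau_0\rho(s)^2}\mathcal V(u(t))\,dt\ge\alpha\,\tau_0\rho(s)^2\quad\text{for all }s\in I.
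\end{equation}
\end{lemma}

\begin{proof}
If $\lambda=1$, then $\Theta(f)$ is positive definite and the first claim is clear. Let $\lambda=-1$. After a rotation, $\Theta(f)$ is diagonal. Let $P=\kappa^{-1}\|f\|_{L^{p+1}}^{p+1}$, and define $\gamma_j>-1$ by
$$n\kappa^{-1}\|\nabla\partial_jf\|_{L^2}^2=P(1+\gamma_j).$$
The eigenvalues of $\Theta(f)$ are $2\kappa P\gamma_j/n$. By \eqref{Sob} and \eqref{Below}, $\Gamma=\sum_j\gamma_j$ is positive. We must show that $|\gamma_j|<\Gamma$ for all $j$.

We apply \eqref{Sob} to $f(\mu_1x_1,\dots,\mu_nx_n)$ with $\prod\mu_j=1$, and use $(\sum\mu_j^2\xi_j^2)^2\le|\xi|^2\sum\mu_j^4\xi_j^2$. Taking $\mu_j^4$ proportional to $(1+\gamma_j)^{-1}$, we get $P^{-4}\le\prod(1+\gamma_j)$. The energy condition in \eqref{Below} gives $P(4+\Gamma)<4$. Hence $(1+\Gamma/4)^4<\prod(1+\gamma_j)$. In terms of the nonnegative convex function $\psi(x)=x-\log(1+x)$, this says that
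$$\sum_j\psi(\gamma_j)<4\psi(\Gamma/4)\le\psi(\Gamma).$$
Since $\psi(|x|)\le\psi(x)$ and $\psi$ increases on $[0,\infty)$, we obtain $|\gamma_j|<\Gamma$.

If \eqref{LowerV} failed, Proposition \ref{PropComp} would give a critical solution $v$ with $\mathcal V(v(t))=0$ for all small $t\ge0$. Then $v$ would vanish on an interval, which is absurd.
\end{proof}

The transverse directions are provided by the following proposition, proved in the appendix.

\begin{proposition}\label{PropGeo}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ with the following property. Given finitely many balls $B(y_j,r_j)\subset\R^n$, there are a map $f:\R^n\to\R^n$ and matrices $D_j$ such that
$$\Lip f\le2,\qquad\sup_x|f(x)-x|\le C_\varepsilon\Big(\sum_jr_j^2\Big)^{1/2},\qquad\|D_j\|_1\le1+\varepsilon,$$
and $|f(x)-f(y_j)-D_j(x-y_j)|\le\varepsilon|x-y_j|$ for $x\in B(y_j,r_j)$.
\end{proposition}

The resulting vector field is only Lipschitz, so we use a paradifferential form of the Virial identity. Let $\chi$ be a nonnegative radial mollifier supported in the unit ball. For a Lipschitz vector field $\varphi$, let
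$$\varphi_M=\varphi*M^n\chi(M\cdot),\qquad X_M=\varphi_M\cdot\nabla+\tfrac12\dv\varphi_M,\qquad R_M=Q_MX_MQ_M-\varphi\cdot\nabla P_M.$$
For $w\in\dot H^2$, we set
\begin{align*}
\mathcal G_M(\varphi,w)&=\langle\Delta Q_Mw,[\Delta,X_M]Q_Mw\rangle-\langle F(w),R_Mw\rangle,\\
\mathcal G(\varphi,w)&=\sum_M\mathcal G_M(\varphi,w)-\frac{\lambda}{p+1}\int_{\R^n}\dv\varphi\,|w|^{p+1}dx,
\end{align*}
where $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. Since $|\nabla^k\varphi_M|\lesssim_kM^{k-1}\Lip\varphi$ for $k\ge1$,
\begin{equation}\label{Comm}
\|[\Delta,X_M]Q_Mw\|_{L^2}\lesssim\Lip\varphi\,\|\Delta Q_Mw\|_{L^2}.
\end{equation}
If $k_M$ is the kernel of $Q_M$, then
$$R_Mw(x)=\int k_M(x-x')\Big[(\varphi_M(x')-\varphi(x))\cdot\nabla+\tfrac12\dv\varphi_M(x')\Big]Q_Mw(x')\,dx',$$
and $|\varphi_M(x')-\varphi(x)|\le(|x-x'|+M^{-1})\Lip\varphi$. Therefore
\begin{equation}\label{Rem}
|R_Mw|\lesssim\Lip\varphi\ \big(M^{n-2}\langle M\cdot\rangle^{-n-1}\big)*|\Delta w|.
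\end{equation}
The sum of these kernels over $M$ is $O(|x|^{2-n})$. By the Hardy--Littlewood--Sobolev inequality, $\|\sum_M|R_Mw|\|_{L^{p+1}}\lesssim\Lip\varphi\,\|\Delta w\|_{L^2}$. Thus $\mathcal G$ is well defined, and it is Lipschitz in $w$ on bounded subsets of $\dot H^2$, uniformly for $\Lip\varphi\le3$. It does not change if a constant is added to $\varphi$, or if $(\varphi,w)$ is replaced by $(\rho^{-1}\varphi(y+\rho\,\cdot),\rho^{(n-4)/2}w(y+\rho\,\cdot))$ with $\rho$ dyadic.

\begin{lemma}\label{LemAffine}
Let $w\in K'$ and $\Lip\varphi\le3$. Suppose that $|\varphi(x)-\varphi(0)-Lx|\le\varepsilon|x|$ for $|x|<1/\varepsilon$. Then $\mathcal G(\varphi,w)=\tr(\Theta(w)L)+o(1)$ as $\varepsilon\to0$, uniformly in $w$, $\varphi$ and $L$.
\end{lemma}

\begin{proof}
By compactness, it suffices to consider a fixed $w$ and fields $\varphi^k\to Lx$ locally uniformly, with $\Lip\varphi^k\le3$. Then $\dv\varphi^k\to\tr L$ weakly-$*$ in $L^\infty$. By \eqref{Comm}, \eqref{Rem} and dominated convergence, $\mathcal G(\varphi^k,w)\to\mathcal G(Lx,w)$.

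To compute the limit, we may assume by density that $\hat w\in C_c^\infty(\R^n\setminus\{0\})$. For $\varphi=Lx$, the operator $X_M=X$ does not depend on $M$, and $[\Delta,X]=2\sum L_{jk}\partial_j\partial_k$. The commutators $[X,Q_M]$ are Fourier multipliers, so that $2\sum Q_M[X,Q_M]=[X,\sum Q_M^2]=0$. Hence $\sum Q_MXQ_Mw=Xw$ and $\sum R_Mw=\frac12(\tr L)w$. Since $\frac12-\frac1{p+1}=\frac2n$, we get $\mathcal G(Lx,w)=\tr(\Theta(w)L)$.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{PropVir}
Let $u$ be critical. Then $t_2-t_1\lesssim\rho(t_1)^2+\rho(t_2)^2$ for all $t_1<t_2$ in $I$.
\end{proposition}

\begin{proof}
Let $s_0=t_1$ and $s_{j+1}=s_j+\tau_0\rho(s_j)^2$. By \eqref{LocConst}, $\rho$ is bounded from below on $[t_1,t_2]$. So there is a first index $J$ with $s_J\ge t_2$, and $\rho(s_J)\simeq\rho(t_2)$. We may therefore assume that $t_2=s_J$. Then
\begin{equation}\label{SumRho}
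T:=t_2-t_1=\tau_0\sum_{j<J}\rho(s_j)^2,
\end{equation}
and in particular $\rho(t)\lesssim\sqrt T$ on $[t_1,t_2]$.

Let $\varepsilon>0$ be small. We apply Proposition \ref{PropGeo} to the balls $B(y(s_j),\rho(s_j)/\varepsilon)$, $j<J$, and we set $\varphi(x)=x-f(x)$. Then $\Lip\varphi\le3$, and by \eqref{SumRho}, $\|\varphi\|_{L^\infty}\le C'_\varepsilon\sqrt T$ for some $C_\varepsilon'\ge1$. We choose a dyadic number $M_0\simeq\varepsilon/(C'_\varepsilon\sqrt T)$ and define the Virial action
$$A(t)=\sum_{M\ge M_0}\langle Q_Mu_t,X_MQ_Mu\rangle.$$
The term of index $M$ is $O\big((M^{-1}\|\varphi\|_{L^\infty}+M^{-2})\|\Delta Q_Mu\|_{L^2}\big)$, so that
\begin{equation}\label{BoundA}
|A(t)|\lesssim_\varepsilon T\sum_{M\ge M_0}\frac{M_0}M\|\Delta Q_Mu(t)\|_{L^2}.
\end{equation}

Since $X_M$ is antisymmetric, the terms quadratic in $u_t$ and the mass term drop out when we differentiate, and \eqref{Beam} gives
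$$-\frac d{dt}\langle Q_Mu_t,X_MQ_Mu\rangle=\mathcal G_M(\varphi,u)-\langle F(u),\varphi\cdot\nabla P_Mu\rangle.$$
We integrate over $[t_1,t_2]$ and sum over $M\ge M_0$. The last terms can be summed because $F(u)\in N$ and $\Delta u\in L^{q_0}$ on this interval. These bounds and $\nabla P_{<M_0}u\in L^\infty L^{p+1}$ also show that $|u(t)|^{p+1}\in W^{1,1}$ for almost every $t$, so we may integrate by parts in $\langle F(u),\varphi\cdot\nabla u\rangle$. We obtain
\begin{equation}\label{VirId}
A(t_1)-A(t_2)=\int_{t_1}^{t_2}\Big(\mathcal G(\varphi,u)-\sum_{M<M_0}\mathcal G_M(\varphi,u)+\langle F(u),\varphi\cdot\nabla P_{<M_0}u\rangle\Big)dt.
\end{equation}
We have $Q_Mu=Q_MP_{\le M_0}u$ for $M<M_0$, and $M_0\|\varphi\|_{L^\infty}\lesssim1$. By \eqref{Comm}, \eqref{Rem} and Bernstein's inequality, the last two terms in the integral are $O(\|\Delta P_{\le M_0}u(t)\|_{L^2})$. Since $M_0\rho(t)\lesssim\varepsilon$ and $K$ is precompact, this is $o(1)$ as $\varepsilon\to0$. For $s_j\le t\le s_{j+1}$, we rescale by $\rho(s_j)$ around $y(s_j)$. Lemma \ref{LemAffine} with $L=\mathrm{Id}-D_j$ and \eqref{Trace} give
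$$\mathcal G(\varphi,u(t))\ge\mathcal V(u(t))-o(1).$$
All these errors are uniform in $t$, $t_1$ and $t_2$. By \eqref{LowerV}, we can fix $\varepsilon$, depending only on $u$, so that
$$A(t_1)-A(t_2)\ge\alpha T/2.$$
On the other hand, by precompactness of $K$, the sum in \eqref{BoundA} tends to $0$ uniformly as $M_0\rho(t)\to0$. Hence $M_0\rho(t_1)+M_0\rho(t_2)\gtrsim1$, which is the claim.
\end{proof}

\begin{corollary}\label{CorSS}
There is a critical solution with $m=0$ and lifespan $(0,\infty)$ such that
\begin{equation}\label{SS}
\{g_{\sqrt t,0}\,\bar u(t):t>0\}\quad\text{is precompact in }\En.
\end{equation}
\end{corollary}

\begin{proof}
Let $u$ be critical. By \eqref{LocConst}, $\rho(t)^2\lesssim\mathrm{dist}(t,\partial I)$. By Proposition \ref{PropVir}, $I$ is therefore unbounded, and reversing time we may assume that $\sup I=+\infty$. Fix $t_0\in I$. For large $t$, Proposition \ref{PropVir} gives $\rho(t)^2\gtrsim t$, and so $m=0$ by \eqref{MassBound}.

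Let $v$ be the limit of $u^{[s_k]}$ for some sequence $s_k\to+\infty$. The times $\sigma_k=(t_0-s_k)/\rho(s_k)^2$ are negative and bounded, and we may assume that they converge. Since $\bar u^{[s_k]}(\sigma_k)=g_{\rho(s_k),y(s_k)}\bar u(t_0)\rightharpoonup0$, their limit is not in the lifespan of $v$. So $v$ is a critical solution with zero mass whose lifespan is bounded from below. After a time translation, this lifespan is $(0,\infty)$.

Now let $\rho$ and $y$ be the parameters of $v$. We have $\rho(t)^2\lesssim t$, and letting $t_1\to0$ in Proposition \ref{PropVir} gives $t\lesssim\rho(t)^2$. By \eqref{LocConst}, $|y(t')-y(t)|\lesssim\sqrt t$ for $t\le t'\le2t$. Summing over dyadic times, we find $y_0$ such that $|y(t)-y_0|\lesssim\sqrt t$. A translation by $y_0$ gives \eqref{SS}.
\end{proof}

\section{Proof of Theorems \ref{MainThm} and \ref{Thm2}}\label{SecProof}

It remains to prove the following proposition. Its proof uses neither the sign of $\lambda$ nor \eqref{Below}.

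\begin{proposition}\label{PropSS}
Let $u$ be a strong solution of \eqref{Beam} on $(0,\infty)$ with $m=0$. If \eqref{SS} holds, then $u=0$.
\end{proposition}

Unique continuation was used against self-similar solutions of the wave equation in \cite{KM2}, where compact support comes from finite speed of propagation. Here we first have to establish decay. Our use of exponential weights is in the spirit of the uniqueness theorems for Schr\"odinger equations in \cite{EKPV,IK}.

We extend $u$ by $0$ to $t\le0$, and we let $h=F(u)$. Since $\bar u(t)\rightharpoonup0$ as $t\to0$, the equation $u_{tt}+\Delta^2u=h$ holds on $\R^{1+n}$. With $z=|\xi|^2$, the spatial Fourier transforms satisfy
$$\partial_t\big(e^{\mp itz}(\hat u_t\pm iz\hat u)\big)=e^{\mp itz}\hat h.$$
By \eqref{SS}, $\hat u_t\pm iz\hat u$ tends to $0$ in $L^2_{loc}(\R^n\setminus\{0\})$ both as $t\to0$ and as $t\to\infty$. As in \cite{TVZ}, we deduce that
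\begin{equation}\label{Duh}
\hat u(t)=\int_0^t\frac{\sin((t-s)z)}z\hat h(s)\,ds,\qquad\int_0^\infty e^{\mp isz}\hat h(s)\,ds=0
\end{equation}
in the sense of distributions on $\R^n\setminus\{0\}$.

Let $b=2n/(n-4)$ and $a=b/p=2n/(n+4)$. We work in the spaces
$$\X=L^\infty(\R,L^{b,\infty}),\qquad\Y=L^\infty(\R,L^{a,\infty}),$$
so that $u\in\X$ and $\||w|^p\|_\Y\simeq\|w\|_\X^p$. The next lemma follows an argument of Meyer \cite{Mey} and Yamazaki \cite{Yam}.

\begin{lemma}\label{LemWeak}
Let $B_\sigma$ be a measurable family of operators with $\|B_\sigma\|_{L^r\to L^r}\lesssim_r1$ for $1<r<\infty$. Then
$$\Big\|\int_\R B_\sigma e^{\pm i\sigma\Delta}\Delta^{-1}g(\sigma)\,d\sigma\Big\|_{L^{b,\infty}}\lesssim\|g\|_\Y.$$
\end{lemma}

\begin{proof}
For $(\tilde a,\tilde b)$ close to $(a,b)$, define $r$ by $1/r'-1/r=1/\tilde a-1/\tilde b-2/n$. Then $\tilde a<r'<2<r<\tilde b$. Fractional integration from $L^{\tilde a}$ to $L^{r'}$ and from $L^r$ to $L^{\tilde b}$, together with the dispersive estimate, gives
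$$\|e^{\pm i\sigma\Delta}\Delta^{-1}\|_{L^{\tilde a}\to L^{\tilde b}}\lesssim|\sigma|^{1-\frac n2(\frac1{\tilde a}-\frac1{\tilde b})}.$$
Let $\nu>0$ be small and $1/b_\pm=1/b\pm2\nu/n$. By real interpolation in $\tilde a$, the norm from $L^{a,\infty}$ to $L^{b_\pm}$ is $O(|\sigma|^{-1\pm\nu})$. So for every $A>0$, the integral over $|\sigma|<A$ is $O(A^\nu\|g\|_\Y)$ in $L^{b_+}$, and the integral over $|\sigma|>A$ is $O(A^{-\nu}\|g\|_\Y)$ in $L^{b_-}$. This is the required bound in $(L^{b_+},L^{b_-})_{1/2,\infty}=L^{b,\infty}$.
\end{proof}

Multiplication by $e^{\beta x_1}$ replaces $\xi$ by $\xi+i\beta e_1$, and hence replaces $z$ by
\begin{equation}\label{Defz}
z=|\xi|^2-\beta^2+2i\beta\xi_1.
\end{equation}

\begin{lemma}\label{LemGauss}
There is $\gamma_0>0$ such that $e^{\gamma_0|x|^2/t}u\in\X$.
\end{lemma}

\begin{proof}
Let $Y(R)=\|\one_{\{\max_j|x_j|>R\sqrt t\}}u\|_\X$. By \eqref{SS}, $Y(R)\to0$ as $R\to\infty$. We claim that
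\begin{equation}\label{Tail}
Y(R+L)\le CY(R)^p+Ce^{-L^2/C}\quad\text{for }R,L\ge1.
\end{equation}
By scaling and symmetry, it suffices to estimate $u(1)$ on $\{x_1>2c\}$, where $2c=R+L$. Let $\Phi(\theta)=\pi^{-1/2}\int_{-\infty}^\theta e^{-r^2}dr$. This is an entire function, and $\Phi(\theta)+\Phi(-\theta)=1$. We multiply the second identity in \eqref{Duh} by $\pm e^{\pm iz}(1-e^{-z})(2iz)^{-1}\Phi(-c/2\mp\xi_1)$ and subtract the results from the first one. This gives $u(1)=\int_0^\infty H_s(D)h(s)\,ds$, where, with $\sigma=1-s$,
$$H_s(\xi)=\one_{\{\sigma>0\}}e^{-z}\frac{\sin(\sigma z)}z+\sgn\sigma\sum_\pm\pm\frac{1-e^{-z}}{2iz}e^{\pm i\sigma z}\,\Phi\big((\tfrac c2\pm\xi_1)\sgn\sigma\big).$$
No polynomial has to be added, since both sides belong to $L^{b,\infty}$ by the bounds below.

Let $k\ge0$ and $\beta=k/(1+s)$, so that $\beta\le k$ and $|\sigma|\beta\le k$. We examine the entire function $H_s$ at $\xi+i\beta e_1$. The first term is a Schwartz function with seminorms $O(e^{Ck^2})$, and it is present only for $0<s<1$. The function $|\xi|^2(1-e^{-z})/z$ has Mikhlin norm $O(e^{Ck^2})$. To see this, write $(1-e^{-z})/z=\int_0^1e^{-rz}dr$ for $|\xi|\le4(1+\beta)$, and use $\mathrm{Re}\,z\ge|\xi|^2/2$ elsewhere. Finally, with $\theta=(c/2\pm\xi_1)\sgn\sigma$, the last two factors in the sum become
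$$e^{\pm i\sigma(|\xi|^2-\beta^2)}\,e^{\sigma\beta c}\,\big[e^{-2|\sigma|\beta\theta}\,\Phi(\theta\pm i\beta\sgn\sigma)\big].$$
We have $|\Phi'(\theta\pm i\beta)|=e^{\beta^2}\Phi'(\theta)$ and $|\Phi(\theta\pm i\beta)|\le e^{\beta^2}\Phi(\theta)$. So the bracket has supremum and variation at most $2e^{\beta^2+\sigma^2\beta^2}$. Altogether,
$$H_s(D+i\beta e_1)=e^{\sigma\beta c+Ck^2}\Big(\one_{\{0<s<1\}}B_s^0+\sum_\pm B_s^\pm e^{\mp i\sigma\Delta}\Delta^{-1}\Big),$$
where $B_s^0:L^{a,\infty}\to L^b$ and $B_s^\pm:L^r\to L^r$ are bounded uniformly in $s$, $k$ and $c$.

We split $h=h^{out}+h^{in}$, where $h^{in}$ is the restriction of $h$ to $\{\max_j|x_j|\le R\sqrt s\}$. Taking $k=0$ and using Lemma \ref{LemWeak}, we see that $h^{out}$ contributes $O(Y(R)^p)$. Since $h^{in}(s)$ has compact support, a shift of contour gives
$$H_s(D)h^{in}(s)=e^{-\beta x_1}H_s(D+i\beta e_1)\big(e^{\beta x_1}h^{in}(s)\big).$$
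We have $e^{-\beta x_1}\le e^{-2\beta c}$ on $\{x_1>2c\}$, and $e^{\beta x_1}\le e^{\beta R(1+s)/2}$ on the support of $h^{in}(s)$. Moreover,
$$-2\beta c+\sigma\beta c+\beta R(1+s)/2=-kL/2.$$
By Lemma \ref{LemWeak}, $h^{in}$ contributes $O(e^{Ck^2-kL/2})$. The choice $k=L/(4C)$ proves \eqref{Tail}.

Fix $1<p_1<p$, a small $\eta>0$, and $R_0\ge1$ with $Y(R_0)\le\eta$. By \eqref{Tail} and induction, $Y(R_j)\le\eta^{p_1^j}$ with $R_{j+1}=R_j+C_\eta p_1^{j/2}$. Since $R_j\lesssim p_1^{j/2}$, we get $Y(R)\lesssim e^{-\gamma R^2}$ for some $\gamma>0$. The lemma follows by summing over shells.
\end{proof}

Let $\Pi_\beta=\pi(D/\beta)$, where $\pi$ is smooth, vanishes for $|\xi|\le2$ and equals $1$ for $|\xi|\ge4$.

\begin{lemma}\label{LemExp}
For all $\beta,\mu>0$, we have $e^{\beta x_1-\mu t}u\in\X$. Moreover, uniformly in $\beta$ and $\mu$,
\begin{equation}\label{High}
\|\Pi_\beta(e^{\beta x_1-\mu t}u)\|_\X\lesssim\|e^{\beta x_1-\mu t}h\|_\Y.
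\end{equation}
\end{lemma}

\begin{proof}
Write $v=e^{\beta x_1-\mu t}u$ and $g=e^{\beta x_1-\mu t}h$. Let $\mathrm H(\gamma)$ be the statement that $v\in\X$ whenever $\beta^2<4\gamma\mu$. Lemma \ref{LemGauss} gives $\mathrm H(\gamma_0)$. It suffices to show that $\mathrm H(\gamma)$ implies $\mathrm H(p\gamma)$, together with \eqref{High} for $\beta^2<4p\gamma\mu$.

Assume $\mathrm H(\gamma)$. If $\beta^2<4\gamma\mu$ and $\varepsilon$ is small, then $\beta x_1-\mu t+\varepsilon(t+|x|^2/t)$ is a convex combination of $\gamma_0|x|^2/t$ and of a linear function to which $\mathrm H(\gamma)$ applies. So $e^{\varepsilon(t+|x|^2/t)}v\in\X$. Since $|h|=|u|^p$, it follows that
\begin{equation}\label{L1}
v\in L^1(\R^{1+n})\ \text{ if }\beta^2<4\gamma\mu,\qquad g\in\Y\cap L^1(\R^{1+n})\ \text{ if }\beta^2<4p\gamma\mu.
\end{equation}
By Lemma \ref{LemGauss}, $\hat u(t)$ and $\hat h(t)$ are entire functions of $\zeta_1=\xi_1+i\beta$. The first identity in \eqref{Duh} thus holds for all $\zeta_1$, with $z$ given by \eqref{Defz}. Fix $\xi'=(\xi_2,\dots,\xi_n)$. Since $|e^{\mp isz}|=e^{\pm2s\beta\xi_1}$, we see from \eqref{L1} that
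$$\Psi_\pm(\zeta_1)=\int_0^\infty e^{\mp isz}\hat h(s,\zeta_1,\xi')\,ds$$
is holomorphic in the sector $0<\beta<\mp8p\gamma\xi_1$. In the smaller sector $0<\beta<\mp8\gamma\xi_1$, the function $e^{\mp isz}\hat u(s,\zeta_1,\xi')$ is also integrable in $s$. There, we test $\hat u_{ss}+z^2\hat u=\hat h$ against $e^{\mp isz}\chi_0(s/T)$, where $\chi_0\in C_c^\infty(\R)$ equals $1$ near $0$. Letting $T\to\infty$ gives $\Psi_\pm=0$. By analytic continuation, $\Psi_\pm=0$ in the larger sector.

Now let $\beta^2<4p\gamma\mu$ and $d_\pm=\mu\pm2\beta\xi_1$. We expand the sine in \eqref{Duh} into two exponentials. If $d_\pm<0$, then $\zeta_1$ lies in the larger sector, and in the corresponding term we may replace $\int_0^t$ by $-\int_t^\infty$. Hence, for almost every $\xi$,
\begin{equation}\label{Rep}
\hat v(t,\xi)=\sum_\pm\frac{\pm1}{2iz}\int_\R\sgn\sigma\,\one_{\{\sigma d_\pm>0\}}e^{-\sigma d_\pm}e^{\pm i\sigma(|\xi|^2-\beta^2)}\hat g(t-\sigma,\xi)\,d\sigma.
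\end{equation}
The function $\one_{\{\sigma d_\pm>0\}}e^{-\sigma d_\pm}$ of $\xi_1$ has supremum and variation at most $2$. The function $\pi(\xi/\beta)|\xi|^2/z$ is a Mikhlin multiplier, uniformly in $\beta$. So \eqref{High} follows from Lemma \ref{LemWeak}.

Finally, $|\hat v|\lesssim\mu^{-1}\|g\|_{L^1}$. This follows from \eqref{Rep} where $|z|\ge\mu/2$. Elsewhere it follows from \eqref{Duh} and $|e^{-\mu\sigma}\sin(\sigma z)/z|\le\sigma e^{-\mu\sigma/2}$ for $\sigma\ge0$. Thus $(1-\Pi_\beta)v\in\X$ as well, and $\mathrm H(p\gamma)$ holds.
\end{proof}

We also need a uniform bound for the low frequencies, where the conjugated operator may have nearly double characteristics. We obtain it by letting the weight vary slightly, as in the classical construction of fundamental solutions, see H\"ormander \cite{Hor}.

\begin{lemma}\label{LemCarl}
Let $0<c\le\beta$, $r\in\R$, $\ell=x_1-ct-r$ and $0<\varepsilon\le1/4$. Then, with $C$ depending only on $n$,
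$$\|e^{\beta\ell}u\|_\X\le C\varepsilon^{-C}\sup_{|\theta-1|\le\varepsilon}\|e^{\theta\beta\ell}h\|_\Y.$$
\end{lemma}

\begin{proof}
By scaling, we may assume that $\beta=1$ and $c\le1$. We take $\ell$ as a new coordinate $x_1$. This preserves $\X$, $\Y$ and spatial multipliers. By Lemma \ref{LemExp}, $v_\theta=e^{\theta x_1}u\in\X$ and $g_\theta=e^{\theta x_1}h\in\Y$ for all $\theta>0$. They satisfy $Z(D_t,D_1+i\theta,D')v_\theta=g_\theta$, where
$$Z(\tau,\zeta_1,\xi')=(\zeta_1^2+|\xi'|^2)^2-(\tau-c\zeta_1)^2.$$
Let $\Omega(\tau,\xi')$ be a fixed smooth compactly supported function which equals $1$ for $|\tau|\le100$, $|\xi'|\le4$. We use the same letter for the associated multiplier, which is bounded on $\X$. We write
$$v_1=(1-\Omega)\Pi_1v_1+(1-\Omega)(1-\Pi_1)v_1+\Omega v_1.$$
The first term is controlled by \eqref{High}. The second has frequencies $|\xi|\le4$ and $|\tau|\ge100$, where $|Z(\tau,\xi_1+i,\xi')|\gtrsim\tau^2$. It is therefore the convolution of $g_1$ with a kernel of size $O(\langle(t,x)\rangle^{-n-3})$. Such a convolution maps $\Y$ to $\X$.

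For the third term, we use a partition of unity to write $\Omega$ as a sum of $O(\varepsilon^{-4n})$ functions $\Omega_j$. Each is supported in a ball whose radius is a small multiple of $\varepsilon^4$. At the center of such a ball, $Z$ is a monic quartic polynomial in $\zeta_1$ with bounded coefficients. We choose $\theta_j^-\in[1-\varepsilon,1]$ and $\theta_j^+\in[1,1+\varepsilon]$ at distance at least $\varepsilon/8$ from the imaginary parts of its four roots. Then, for $\theta=\theta_j^\pm$,
$$|Z(\tau,\xi_1+i\theta,\xi')|\gtrsim\varepsilon^4\langle\xi_1\rangle^4\quad\text{for all }\xi_1\in\R.$$
This holds at the center, and hence on the whole ball, because $|\nabla_{\tau,\xi'}Z|\lesssim\langle\xi_1\rangle^2$. So the multiplier $\Omega_j/Z$ has a kernel of size $O(\varepsilon^{-C}\langle(t,x)\rangle^{-n-3})$, and $\|\Omega_jv_\theta\|_\X\lesssim\varepsilon^{-C}\|g_\theta\|_\Y$ for these two values of $\theta$. Since $\Omega_j$ commutes with functions of $x_1$,
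$$|\Omega_jv_1|\le|\Omega_jv_{\theta_j^-}|+|\Omega_jv_{\theta_j^+}|.$$
Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropSS}]
Fix $c>0$, and let $U_r(\beta)=\|e^{\beta(x_1-ct-r)}u\|_\X$. This is finite for $\beta>0$ by Lemma \ref{LemExp}. By Lemma \ref{LemCarl},
\begin{equation}\label{Rec}
U_r(\beta)\le C\varepsilon^{-C}\sup_{|\theta-1|\le\varepsilon}U_r(\theta\beta/p)^p\quad\text{for }\beta\ge c.
\end{equation}
We claim that there is $\eta>0$ such that, for all $r$ and all $\beta_0\ge c$,
\begin{equation}\label{Claim}
\sup_{[\beta_0,4\beta_0]}U_r\le\eta\quad\Longrightarrow\quad u=0\ \text{ on }\{x_1-ct>r-1/\beta_0\}.
\end{equation}
Indeed, let $\varepsilon_i=2^{-i-3}$ for $i\ge0$, and
$$J_j=\Big[p^j\beta_0\prod_{i<j}(1-\varepsilon_i)^{-1},\ 4p^j\beta_0\prod_{i<j}(1+\varepsilon_i)^{-1}\Big].$$
This interval contains $2p^j\beta_0$. If $\beta\in J_{j+1}$ and $|\theta-1|\le\varepsilon_j$, then $\theta\beta/p\in J_j$. By \eqref{Rec}, the numbers $a_j=\sup_{J_j}U_r$ satisfy $a_{j+1}\le C_1^{j+1}a_j^p$. Hence $a_j\le(C_2\eta)^{p^j}$, with $C_2$ depending only on $n$. We take $\eta=e^{-3}/C_2$. The $\X$-norm of $u$ on the set in \eqref{Claim} is then at most $e^{2p^j}a_j\le e^{-p^j}$ for all $j$. This proves \eqref{Claim}.

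We have $U_r(\beta)=e^{-\beta r}U_0(\beta)$, and $U_0\le U_0(c)+U_0(4c)$ on $[c,4c]$. So \eqref{Claim} applies with $\beta_0=c$ when $r$ is large, and
$$r_*=\inf\{r>0:u=0\text{ on }\{x_1-ct>r\}\}$$
is finite. Suppose that $r_*>0$. For $0<d<r_*/2$,
$$U_{r_*}(\beta)\lesssim e^{-\beta d}+\sup_{t>0}\|u(t)\|_{L^b(\{r_*-d<x_1-ct<r_*\})}.$$
In the variable $x/\sqrt t$, this slab has width at most $\sqrt d$ if $t\ge d$. If $t\le d$, it lies at distance at least $r_*/(2\sqrt d)$ from the origin. By \eqref{SS}, the supremum therefore tends to $0$ with $d$. Hence $U_{r_*}(\beta)\to0$ as $\beta\to\infty$, and \eqref{Claim} with $\beta_0$ large contradicts the definition of $r_*$.

Thus $u=0$ for $x_1>ct$. Letting $c\to0$, we get $u=0$ for $x_1>0$. The same argument applies after the reflection $x_1\mapsto-x_1$, so $u=0$.
\end{proof}

Proposition \ref{PropSS} contradicts Corollary \ref{CorSS}. Hence $E_{max}=E_*$, and Theorems \ref{Thm2} and \ref{MainThm} are proved.

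\section{Appendix}

Here we prove Proposition \ref{PropGeo}. The construction is guided by the work of Alberti, Cs\"ornyei and Preiss \cite{ACP} on planar sets of small measure, by the Lipschitz perturbations of Bate \cite{Bate}, and by the theorem of De Philippis and Rindler \cite{DR} that a divergence-free matrix measure cannot have full rank on its singular part. We do not use these results. We start with a planar lemma, whose proof uses convex envelopes as in the Alexandrov--Bakelman--Pucci estimate, see \cite{CC}.

\begin{lemma}\label{LemPlane}
Consider finitely many discs in $\R^2$ with radii $r_j$, and let $\delta^2=\sum r_j^2$. There is a smooth function $\psi$ such that $0\le\nabla^2\psi\le\mathrm{Id}$ and $|\nabla\psi|\lesssim\delta$ on $\R^2$, and $\Delta\psi=1$ on the discs.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of the closed discs with the same centers and radii $2r_j$. Let $h=\min r_j$, and let $\mathcal Aw(x)$ be the mean of $w$ over $B(x,h)$. For $0<\eta<1$, let $w_0(x)=\eta|x|^2/2$. Consider the family of convex functions $w\le w_0$ such that $\mathcal Aw-w\ge h^2$ on $\Sigma$. It is not empty: take a convex function of linear growth which equals $2|x|^2$ on a large disc, and subtract a large constant. The supremum of the family belongs to the family. From now on, $w$ denotes this supremum.

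Let $G=\min(w_0,\mathcal Aw-h^2)$ on $\Sigma$ and $G=w_0$ elsewhere. The convex envelope of $G$ lies above $w$. It therefore belongs to the family, and so it equals $w$. Since $G$ is lower semicontinuous and superlinear, every $x$ is a finite convex combination $\sum\theta_ix_i$ with $w(x)=\sum\theta_iw(x_i)$ and $w(x_i)=G(x_i)$. At each $x_i$ we have $\mathcal Aw-w\le h^2$. Indeed, either equality holds, or $w(x_i)=w_0(x_i)$ and $\mathcal Aw-w\le\mathcal Aw_0-w_0\le h^2$ at $x_i$. As $\mathcal Aw$ is convex, we conclude that
\begin{equation}\label{Mean}
0\le\mathcal Aw-w\le h^2\ \text{ on }\R^2,\qquad\mathcal Aw-w=h^2\ \text{ on }\Sigma.
\end{equation}

Next we bound the subdifferential $\partial w$. Subtract from $w$ a supporting affine function at a point $x_0$. The result is nonnegative and convex, with mean at most $h^2$ on $B(x_0,h)$. It is thus at most $4h^2$ on $B(x_0,h/2)$, and its subgradients on $B(x_0,h/4)$ are at most $16h$ in norm. Covering $\Sigma$ by $O(\delta^2/h^2)$ discs of radius $h/4$, we get $|\partial w(\Sigma)|\lesssim\delta^2$.

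Suppose that $w(y)<w_0(y)$. The functions $G(x)-\eta y\cdot x$ and $w(x)-\eta y\cdot x$ have the same minimum, which is smaller than that of $w_0(x)-\eta y\cdot x$. So this minimum is attained on $\Sigma$, and $\eta y\in\partial w(\Sigma)$. Hence $|\{w<w_0\}|\lesssim\delta^2/\eta^2$. Every disc of radius $R=C\delta/\eta$ therefore contains a point $y$ with $w(y)=w_0(y)$, and at such a point $\partial w(y)=\{\eta y\}$. Given $\zeta\in\partial w(x)$, write $\zeta-\eta x=|\zeta-\eta x|e$ with $|e|=1$, and choose such a point $y$ in $B(x+2Re,R)$. The monotonicity of $\partial w$ gives
$$R|\zeta-\eta x|\le(\zeta-\eta x)\cdot(y-x)\le\eta|y-x|^2\le9\eta R^2.$$
Thus $|\zeta|\lesssim\delta+\eta|x|$.

The function $k=(2\pi h^2)^{-1}(\mathcal A\log|\cdot|-\log|\cdot|)$ is nonnegative, vanishes outside $B(0,h)$, and has integral $1/8$. So $k*w$ is convex, $\Delta(k*w)=h^{-2}(\mathcal Aw-w)$, and $|\nabla(k*w)|\lesssim\delta+\eta|x|$. By \eqref{Mean}, the Hessian of $k*w$ lies between $0$ and $\mathrm{Id}$, and its Laplacian equals $1$ on $\Sigma$. We subtract its value at $0$ and let $\eta\to0$ along a subsequence. Mollifying the limit at scale $h/2$ gives $\psi$.
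\end{proof}

\begin{proof}[Proof of Proposition \ref{PropGeo}]
Let $\delta^2=\sum r_j^2$. For each coordinate plane $P$ of $\R^n$, with orthogonal projection $\pi_P$, let $\psi_P$ be given by Lemma \ref{LemPlane} for the projected balls. Let $\psi=n^{-2}\sum_P\psi_P\circ\pi_P$. Then $0\le\nabla^2\psi\le\mathrm{Id}$ and $|\nabla\psi|\lesssim\delta$.

Let $x$ belong to one of the balls, and let $V$ be a two-dimensional subspace. By the Cauchy--Binet formula, there is $P$ such that $\pi_P|_V$ has determinant at least $1/n$ in absolute value. Both of its singular values are then at least $1/n$. Since $\nabla^2\psi_P(\pi_Px)$ has an eigenvalue at least $1/2$, some unit vector $e\in V$ satisfies $\nabla^2\psi(x)(e,e)\ge c_0:=1/(2n^4)$. Hence at most one eigenvalue of $\nabla^2\psi(x)$ is smaller than $c_0$. The map $x\mapsto x-\nabla\psi(x)$ is thus $1$-Lipschitz, and on the balls the product of the two largest singular values of its differential is at most $1-c_0$.

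This map sends our balls into balls with the same radii. So we can repeat the construction with those balls and compose the maps. The product of the two largest singular values is the norm of the second exterior power, and is therefore submultiplicative. After $J$ steps, the second singular value is at most $(1-c_0)^{J/2}$ on the original balls. Taking $J$ large in terms of $\varepsilon$, we obtain a smooth $1$-Lipschitz map $f_0$ such that $|f_0(x)-x|\lesssim_\varepsilon\delta$ everywhere and $\|\nabla f_0\|_1\le1+\varepsilon$ on the balls.

It remains to make the map almost affine on each ball. Let $\eta$ be a small multiple of $\varepsilon$, and construct $f_0$ for the enlarged balls $B(y_j,2\eta^{-2}r_j)$. With the mollifier $\chi$ of Section \ref{SecVir}, set
$$\varrho(x)=\max_j\big(\eta^{-1}r_j-\eta|x-y_j|\big)_+,\qquad f(x)=\int f_0\big(x+\varrho(x)x'\big)\chi(x')\,dx'.$$
The function $\varrho$ is $\eta$-Lipschitz and bounded by $\delta/\eta$. So $\Lip f\le1+\eta$ and $|f(x)-x|\lesssim_\varepsilon\delta$. Fix $j$, and let
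$$\varrho_j=\varrho(y_j)\ge r_j/\eta,\qquad\tilde f_j(x)=\int f_0(x+\varrho_jx')\chi(x')\,dx',\qquad D_j=\nabla\tilde f_j(y_j).$$
If the maximum defining $\varrho_j$ is attained at the index $i$, then $B(y_j,\varrho_j)\subset B(y_i,2\eta^{-2}r_i)$. By convexity of the norm, $\|D_j\|_1\le1+\varepsilon$. Finally, $|f(x)-\tilde f_j(x)|\le\eta|x-y_j|$ and $|\nabla^2\tilde f_j|\lesssim1/\varrho_j\le\eta/r_j$. Hence
$$|f(x)-f(y_j)-D_j(x-y_j)|\lesssim\eta|x-y_j|\quad\text{on }B(y_j,r_j),$$
which gives the result by our choice of $\eta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, \emph{European Congress of Mathematics}, Eur. Math. Soc., 2005, 3--22.

\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, \emph{Amer. J. Math.} 121 (1999), 131--175.

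\bibitem{Bate} D. Bate, Purely unrectifiable metric spaces and perturbations of Lipschitz functions, \emph{Acta Math.} 224 (2020), 1--65.

\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, \emph{Proc. Amer. Math. Soc.} 88 (1983), 486--490.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem{CN} T. Candy and K. Nakanishi, Scattering for the 4D Zakharov system below the ground state, arXiv:2606.19634.

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016), 1017--1039.

\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce and L. Vega, On uniqueness properties of solutions of Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 31 (2006), 1811--1823.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I, II}, Springer, 1983.

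\bibitem{IMN} S. Ibrahim, N. Masmoudi and K. Nakanishi, Scattering threshold for the focusing nonlinear Klein--Gordon equation, \emph{Anal. PDE} 4 (2011), 405--460.

\bibitem{IKN} T. Inui, K. Komada and K. Nishimura, Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity, arXiv:2610.05802.

\bibitem{IN} T. Inui and K. Nishimura, Scattering for the quadratic NLS system in $\R^5$ without mass resonance or radial symmetry, arXiv:2609.32364.

\bibitem{IK} A. Ionescu and C. Kenig, $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations, \emph{Acta Math.} 193 (2004), 193--239.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998), 955--980.

\bibitem{KM1} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006), 645--675.

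\bibitem{KM2} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, \emph{Acta Math.} 201 (2008), 147--212.

\bibitem{KTV} R. Killip, T. Tao and M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, \emph{J. Eur. Math. Soc.} 11 (2009), 1203--1258.

\bibitem{Lev} S. Levandosky, Decay estimates for fourth order wave equations, \emph{J. Differential Equations} 143 (1998), 360--413.

\bibitem{LevStr} S. Levandosky and W. Strauss, Time decay for the nonlinear beam equation, \emph{Methods Appl. Anal.} 7 (2000), 479--488.

\bibitem{Lieb} E. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, \emph{Ann. of Math.} 118 (1983), 349--374.

\bibitem{Mey} Y. Meyer, Wavelets, paraproducts, and Navier--Stokes equations, \emph{Current developments in mathematics 1996}, International Press, 105--212.

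\bibitem{MXZ} C. Miao, G. Xu and L. Zhao, Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equations of fourth order in dimensions $d\ge9$, \emph{J. Differential Equations} 251 (2011), 3381--3402.

\bibitem{Pau1} B. Pausader, Scattering and the Levandosky--Strauss conjecture for fourth-order nonlinear wave equations, \emph{J. Differential Equations} 241 (2007), 237--278.

\bibitem{Pau2} B. Pausader, Scattering for the Beam equation in low dimensions, arXiv:0903.3777.

\bibitem{Pau3} B. Pausader, The cubic fourth-order Schr\"odinger equation, \emph{J. Funct. Anal.} 256 (2009), 2473--2517.

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, \emph{Forum Math.} 20 (2008), 881--919.

\bibitem{Yam} M. Yamazaki, The Navier--Stokes equations in the weak-$L^n$ space with time-dependent external force, \emph{Math. Ann.} 317 (2000), 635--675.

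\end{thebibliography}

\end{document}
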